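\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{model}[theorem]{Model}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\MMSE}{\mathsf{MMSE}}
\newcommand{\amp}{\mathrm{AMP}}

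\title{Approximate Message Passing Is Optimal among Polynomials\\ of Linear Degree in Generalized Linear Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Consider estimating a vector in $\RR^n$ with i.i.d.\ entries from $N\approx\alpha n$ noisy Gaussian measurements, as in compressed sensing, perceptron learning, or phase retrieval. A long-standing conjecture says that no efficient algorithm has a smaller mean squared error than Bayesian approximate message passing (AMP), even when the posterior mean does much better. We prove the low-degree form of this conjecture. The prior may be any distribution with a finite second moment, and the labels may be any randomized function of the measurements, provided that the measurements contain some Gaussian noise.

(1) For every $\varepsilon>0$ there is $c>0$ such that no polynomial of degree $cn$ improves by $\varepsilon$ on the error at which the state evolution of AMP is blocked. The coefficients of the polynomial may depend arbitrarily on the labels. For linear regression, this error equals the error of AMP for all but countably many $\alpha$.

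(2) Consequently, below the AMP threshold for compressed sensing or perceptron learning, polynomials of degree $o(n)$ have an error that stays bounded away from zero as the noise vanishes.

Optimality of AMP in these models was previously known among first-order methods with a bounded number of iterations. Among polynomials it was known for bounded degree, in the different problem of rank-one matrix estimation. Our proof starts from the Hermite calculus that Mao and Wein used for a planted vector in a subspace, and turns it into an induction on the degree whose two steps are the two halves of state evolution.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

A signal with independent entries is observed through random projections, whose number is proportional to the dimension. How accurately can an efficient algorithm estimate it? If computation is free, the answer is an explicit variational formula \cite{RP19,BKM19}. The best known efficient algorithm is Bayesian approximate message passing (AMP) \cite{DMM09,Ran11}, whose error is given by a scalar recursion called state evolution. When the recursion has several fixed points, AMP stops at the least informative one, and its error can be far above the optimum. This regime is called the \emph{hard phase}, and it is conjectured that no efficient algorithm improves on AMP there \cite{KMS12,BKM19,CM22}. In this work we prove that polynomial estimators do not improve on AMP, up to a degree that is linear in the dimension. We first describe the models and results, and compare them with earlier work in Section~\ref{sec:related}.

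\subsection{Models}

Throughout, $n$ is the dimension, $N$ is the sample size, and $N/n\to\alpha\in(0,\infty)$ as $n\to\infty$.

\begin{model}[Generalized linear model]
\label{mod:glm}
Fix a distribution $\pi$ on $\RR$ that is not a point mass and has second moment $\rho<\infty$. Fix $\sigma>0$ and a Markov kernel $\mathsf K$ from $\RR$ to a standard Borel space. Draw $\theta\sim\pi^{\otimes n}$. Independently, draw $X\in\RR^{N\times n}$ and $\xi\in\RR^N$ with i.i.d.\ $\cN(0,1)$ entries, and let $x_a^\top$ be the $a$th row of $X$. Set
\[
z_a=\frac{\langle x_a,\theta\rangle}{\sqrt n}+\sigma\xi_a,\qquad y_a\sim\mathsf K(\cdot\mid z_a)\quad\text{independently for }a\in[N].
\]
We observe $(X,y)$.
\end{model}

\begin{model}[Linear regression]
\label{mod:lin}
This is Model~\ref{mod:glm} with $y_a=z_a$.
\end{model}

\noindent Other examples are the perceptron $y_a=\mathrm{sign}(z_a)$ and phase retrieval $y_a=|z_a|$. No regularity of $\mathsf K$ is assumed.

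\begin{definition}[State evolution]
\label{def:se}
For $s\ge0$ and independent $\vartheta\sim\pi$ and $g\sim\cN(0,1)$, let
\[
\Phi(s):=\EE\big[\EE[\vartheta\mid\sqrt s\,\vartheta+g]^2\big],\qquad \mmse(s):=\rho-\Phi(s).
\]
For $0\le q<\rho+\sigma^2$, draw $\omega\sim\cN(0,q)$, then $z\sim\cN(\omega,\rho+\sigma^2-q)$, then $y\sim\mathsf K(\cdot\mid z)$. Let
\[
J(q):=\EE\bigg[\EE\Big[\frac{z-\omega}{\rho+\sigma^2-q}\;\Big|\;y,\omega\Big]^2\bigg],\qquad F(q):=\Phi\big(\alpha J(q)\big).
\]
State evolution is the recursion $q_0=0$, $q_{t+1}=F(q_t)$. We define
\[
q_\amp:=\lim_{t\to\infty}q_t,\qquad q_*:=\inf\big\{q\in(0,\rho+\sigma^2):F(q)<q\big\}.
\]
\end{definition}

\noindent In Model~\ref{mod:lin} with a bounded prior, the squared error per coordinate of Bayesian AMP after $t$ iterations converges to $\rho-q_t$ \cite{BM11}. The same holds in Model~\ref{mod:glm} under regularity conditions \cite{Ran11,JM13}. Our proofs do not use these facts. The number $q_*$ is the first point beyond which the recursion is pushed back, and it typically equals $q_\amp$ (Proposition~\ref{prop:generic}).

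\subsection{Problem and Main Result}

\begin{problem}[Low-degree estimation]
\label{prob:est}
Let $\mathcal F_D$ be the set of estimators $f(X,y)\in\RR^n$ whose coordinates are polynomials of degree at most $D$ in the entries of $X$, with coefficients that are arbitrary measurable functions of $y$. We aim to bound from below
\[
\MMSE_{\le D}:=\inf_{f\in\mathcal F_D}\frac1n\,\EE\|f(X,y)-\theta\|^2 .
\]
\end{problem}

\noindent The class $\mathcal F_D$ contains all polynomials of degree $D$ in $(X,y)$. It also contains power iteration on a matrix $\sum_a T(y_a)x_ax_a^\top$ with any preprocessing function $T$.

\begin{theorem}[Informal statement of the main result]
In Model~\ref{mod:glm}, if $D=o(n)$, then $\MMSE_{\le D}\ge\rho-q_*-o(1)$. Whenever $q_*=q_\amp$, no polynomial of sublinear degree improves on AMP.
\end{theorem}

\noindent The precise statement is Theorem~\ref{thm:main}. Degree $D$ is commonly used as a proxy for running time $\exp(\tilde O(D))$ \cite{KWB22,Wei25}. Under that heuristic, the theorem predicts that entering the hard phase takes exponential time, as exhaustive search does.

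\subsection{Statistical Reformulations}
\label{sec:reform}

Mao and Wein \cite{MW21} study a vector planted in a random subspace by reading the observed matrix row by row. Each row is Gaussian except along one hidden direction, so the problem becomes non-Gaussian component analysis. Model~\ref{mod:glm} has the same form once we condition on the labels. Let
\begin{equation}
\label{eq:def-u}
m:=\|\theta\|^2+\sigma^2n,\qquad u:=\frac{\theta}{\sqrt m},\qquad h_a:=z_a\sqrt{\frac nm},\qquad \Sigma:=I_n-uu^\top .
\end{equation}
Given $\theta$, the variables $h_a$ are i.i.d.\ $\cN(0,1)$, and $\EE[h_ax_a\mid\theta]=u$. Hence, given $(\theta,h,y)$, the rows of $X$ are independent with
\begin{equation}
\label{eq:ngca}
x_a\sim\cN(h_au,\Sigma).
\end{equation}
Seeing $y_a$ makes the law of $h_a$ non-Gaussian.

The key to the lower bound in \cite{MW21} is that the Hermite moments of order $k$ of such a row factor as $u^{\otimes k}$ times $\He_k(h_a)$. Since $\He_k(h)=\EE(h+\ii\zeta)^k$ for $\zeta\sim\cN(0,1)$, we can restate this factorization as follows.

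\begin{lemma}
\label{lem:complex}
Let $\zeta\in\RR^N$ and $G\in\RR^{N\times n}$ have i.i.d.\ $\cN(0,1)$ entries, independent of everything else. Put
\[
\eta:=h+\ii\zeta,\qquad Z:=\frac{1}{\sqrt m}\,\eta\theta^\top+G .
\]
Then $\EE[f(X)\mid\theta,h,y]=\EE[f(Z)\mid\theta,h,y]$ for every polynomial $f$.
\end{lemma}

\begin{proof}
For $T\in\RR^{N\times n}$, the conditional expectations of $e^{\langle T,X\rangle}$ and $e^{\langle T,Z\rangle}$ both equal $\exp(\langle h,Tu\rangle+\frac12\|T\|^2-\frac12\|Tu\|^2)$. Differentiate at $T=0$.
\end{proof}

For detection, the factorization leads to a closed formula in the overlap moments $\|\EE u^{\otimes k}\|^2$ and the Hermite moments of the non-Gaussian component \cite{MW21}. For estimation, we replace each of these two quantities by the part of the tensor that low-degree polynomials can predict. We then bound them in terms of each other:
\begin{itemize}
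\item If the predictable part of $\eta^{\otimes k}$ has normalized squared size at most $s^k$ for all $k$, then that of $\theta^{\otimes K}$ is at most about $\Phi(s)^K$.
\item If the predictable part of $\theta^{\otimes k}$ is at most $q^k$ for all $k$, then that of $\eta^{\otimes K}$ is at most about $(\alpha J(q))^K$.
\end{itemize}
Each implication is an integration by parts, and its hypothesis is needed only for \emph{derivatives} of the polynomial in its conclusion. Derivatives have smaller degree, so we get an induction, which closes when $F(q)<q$. Proposition~\ref{prop:main} is the rigorous version.

\subsection{Organization}

Section~\ref{sec:related} reviews related work. Section~\ref{sec:results} states the lower bound and applies it to particular models. Section~\ref{sec:proof} contains the main argument, and the appendix contains the remaining proofs.

\subsection{Notation}

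We write $[k]=\{1,\dots,k\}$ and $\NN=\{0,1,\dots\}$. For a multi-index $k$, the symbols $|k|$, $k!$, $\partial^k$ and $\eta^k$ have their usual meanings. The monic Hermite polynomials are $\He_k$, their orthonormal versions are $H_k=\He_k/\sqrt{k!}$, and both extend to multi-indices by products. For vectors, matrices and tensors, $\|\cdot\|$ is the Euclidean norm of the entries, and $\langle\cdot,\cdot\rangle$ is the bilinear pairing, with no complex conjugation. A matrix applied to a tensor acts on each of its indices. The standard basis vectors are $e_a$, and $\preceq$ is the Loewner order. Constants may depend on $\pi,\sigma,\mathsf K,\alpha$.

\section{Related Work}
\label{sec:related}

\subsubsection*{The Hard Phase}
The gap between AMP and the posterior mean in compressed sensing was described by Krzakala et al.\ \cite{KMS12}. The optimal error was determined rigorously by Reeves and Pfister \cite{RP19} for linear regression, and by Barbier et al.\ \cite{BKM19} for generalized linear models. The strongest evidence for hardness that we know of concerns two classes of algorithms. Celentano and Montanari \cite{CM22} treat least squares with convex penalties. Celentano, Montanari, and Wu \cite{CMW20} show that AMP is optimal among first-order methods that perform a bounded number of multiplications by $X$ and $X^\top$; see also \cite{MWu24}. The latter class does not include, for example, spectral methods that need $\log n$ iterations.

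\subsubsection*{Comparison to Montanari and Wein}
The closest result is that of Montanari and Wein \cite{MoW25}. They prove that AMP is optimal among polynomials of \emph{bounded} degree for estimating a rank-one matrix in additive Gaussian noise, by reducing to polynomials indexed by trees. Growing degree and other models are left open there. Regression has an additional obstacle: The covariance $\Sigma$ in \eqref{eq:ngca} depends on the signal, so the noise is not additive and independent of it. We treat regression, allow degree $cn$, and do not expand the estimator over graphs.

\subsubsection*{Low-Degree Estimation}
The low-degree mean squared error was introduced by Schramm and Wein \cite{SW22}. Sohn and Wein \cite{SoW25} located sharp thresholds for several planted matrix and graph problems at degree $n^{\Omega(1)}$; see \cite{FS26} for hypergraphs and tensors. These thresholds mark where nontrivial estimation becomes possible. In the hard phase of linear regression, estimation is already nontrivial, and the task is to find the value of the error. From \cite{SW22,SoW25} we take the idea of bounding $\EE f^2$ from below by an orthogonal expansion in the underlying noise. Induction on the degree has been used for broadcasting on trees by Huang and Mossel \cite{HM25}.

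\subsubsection*{Non-Gaussian Component Analysis and Regression}
Hermite expansion along a hidden direction goes back to the statistical query bounds of \cite{DKS17}, and the low-degree formula that we start from is in \cite{MW21}. Damian et al.\ \cite{DPLB24} condition on the labels in the same way to prove detection lower bounds for single-index models. Low-degree detection bounds for regression with sublinear sparsity appear in \cite{BEH22,AV23}, and for correlated designs in \cite{BDT24,KKMR24}. None of these determines the estimation error in the hard phase with $N\asymp n$.

\subsubsection*{Lattice Basis Reduction and Other Caveats}
Without noise, lattice methods beat AMP for some discrete signals \cite{GKZ21} and for phase retrieval \cite{SZB21}. Some noise is therefore needed for the conjecture itself to hold in general. There are also problems where low-degree bounds do not predict the power of all efficient algorithms \cite{BHJK25,JV26}. Our theorem is unconditional, but it is a statement about polynomials.

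\section{Low-Degree Estimation in Generalized Linear Models}
\label{sec:results}

\subsection{The Lower Bound}

\begin{theorem}
\label{thm:main}
Assume Model~\ref{mod:glm}. For every $q\in(0,\rho+\sigma^2)$ with $F(q)<q$, there is a constant $c>0$ such that
\[
\liminf_{n\to\infty}\MMSE_{\le cn}\ge\rho-q .
\]
In particular, $\liminf_{n\to\infty}\MMSE_{\le D}\ge\rho-q_*$ whenever $D=o(n)$.
\end{theorem}

\noindent The hypothesis involves $F$ at a single point. In the hard phase, $F$ has another fixed point above $q$, and the posterior mean attains it. The theorem says that polynomials of degree $cn$ cannot get past $q$ to reach it.

The next result shows that the bound typically coincides with the error of AMP.

\begin{proposition}
\label{prop:generic}
The limit $q_\amp$ exists and satisfies $q_\amp\le q_*$. If $J(0)>0$, then $q_\amp=q_*$ for all but countably many $\alpha$.
\end{proposition}

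\noindent The condition $J(0)>0$ means that $\EE[z\mid y]$ is not identically zero. It holds for linear regression and for the perceptron. In symmetric problems such as phase retrieval with a centered prior, the recursion started at zero stays there, and AMP is run from a spectral initialization instead. Theorem~\ref{thm:main} covers these problems too, with $q_*$ as the benchmark.

\subsection{Application to Special Models}

In linear regression we have $J(q)=1/(\rho+\sigma^2-q)$. Define
\[
\alpha_\amp:=\sup_{s>0}\,s\cdot\mmse(s),
\]
which is the AMP threshold for compressed sensing in the limit of small noise.

\begin{corollary}
\label{cor:lin}
Assume Model~\ref{mod:lin} and let $D=o(n)$. Then
\[
\liminf_{n\to\infty}\MMSE_{\le D}\ge\sup\Big\{t\ge0:\ \mmse\Big(\frac{\alpha}{\sigma^2+t}\Big)>t\Big\},
\]
and the right-hand side equals $\rho-q_\amp$ for all but countably many $\alpha$. If $\alpha<\alpha_\amp$, it is at least a positive constant that does not depend on $\sigma$. In contrast, if $\pi$ is supported on $L$ points, then exhaustive search has mean squared error at most $6\sigma^2L^{2/\alpha}+o(1)$ per coordinate.
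\end{corollary}

\noindent Thus, for a discrete prior and any $\alpha<\alpha_\amp$, the ratio of the low-degree error to the optimal error tends to infinity as $\sigma\to0$.

Thresholds for other channels are usually computed without noise. Let $F_0$ be the function $F$ of Definition~\ref{def:se} with $\sigma=0$.

\begin{corollary}
\label{cor:small}
Suppose that $F_0(q)<q$ for some $q\in(0,\rho)$. Then for every sufficiently small $\sigma>0$ there is $c>0$ such that $\liminf_{n\to\infty}\MMSE_{\le cn}\ge\rho-q$ in Model~\ref{mod:glm}.
\end{corollary}

\noindent According to the numerical evaluation in \cite{BKM19}, the hypothesis holds up to $\alpha\approx1.49$ for the perceptron with $\pm1$ weights, and up to $\alpha\approx1.13$ for phase retrieval with a Gaussian prior. The corresponding information-theoretic thresholds are about $1.25$ and $1$.

\begin{remark}
Our proof needs $\Sigma$ to be well conditioned, and hence needs $\sigma>0$. It does not cover exactly noiseless measurements, or channels whose noise has no Gaussian part before the nonlinearity. Also, the loss is the squared error of the polynomial itself, so we make no claim about arbitrary post-processing of its output.
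\end{remark}

\section{Proof of the Lower Bound}
\label{sec:proof}

Dividing $\theta$, $\sigma$ and $z$ by $\sqrt{\rho+\sigma^2}$ divides $q$, $F(q)$ and the squared error by $\rho+\sigma^2$. We may therefore assume in this section and in Appendix~\ref{app:good} that
\[
\rho+\sigma^2=1 .
\]

\subsection{Two Integration-by-Parts Identities}

Both identities rest on the following observation. Let $g\sim\cN(0,I_b)$ and $s>0$. Gaussian smoothing preserves the top-degree part of a polynomial, so it is a bijection on polynomials. Hence every polynomial $Q$ on $\RR^b$ can be written as $Q(x)=\EE P(x+g/\sqrt s)$ for a polynomial $P$. Gaussian integration by parts then gives
\begin{equation}
\label{eq:smooth}
P(x+g/\sqrt s)=\sum_{k\in\NN^b}\frac{\partial^kQ(x)}{\sqrt{k!\,s^{|k|}}}\,H_k(g).
\end{equation}
The sum is finite, and complex coefficients are allowed.

\begin{lemma}
\label{lem:stein-col}
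Let $\vartheta\in\RR^b$ be bounded and independent of $g\sim\cN(0,I_b)$. For $s>0$ and $\gamma\in[0,1)$, put
\[
\psi:=\frac{\EE[\vartheta\mid\vartheta+g/\sqrt s\,]-\gamma\vartheta}{1-\gamma},\qquad c_k(\vartheta):=\EE[\psi H_k(g)\mid\vartheta].
\]
Then for every polynomial $Q$,
\[
\EE[\vartheta\,Q(\vartheta)]=\sum_{k\in\NN^b}\frac{\EE[c_k(\vartheta)\,\partial^kQ(\vartheta)]}{\sqrt{k!\,s^{|k|}}}.
\]
\end{lemma}

\begin{proof}
The vector $\psi-\vartheta$ has conditional mean zero given $\vartheta+g/\sqrt s$. Therefore
$\EE[\vartheta Q(\vartheta)]=\EE[\vartheta P(\vartheta+g/\sqrt s)]=\EE[\psi P(\vartheta+g/\sqrt s)]$.
Now apply \eqref{eq:smooth}.
\end{proof}

\begin{lemma}
\label{lem:stein-row}
Let $h\in\RR$ be bounded, let $g,\zeta\sim\cN(0,1)$, and suppose that the three are independent. For $\kappa>0$, put
\[
\eta:=h+\ii\zeta,\qquad \chi:=\EE[h-\sqrt\kappa\,g\mid h+g/\sqrt\kappa\,],\qquad r_k(h):=\EE[\chi H_k(g)\mid h].
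\]
Then for every polynomial $Q$,
\[
\EE[\eta\,Q(\eta)]=\sum_{k\in\NN}\frac{\EE[r_k(h)\,Q^{(k)}(\eta)]}{\sqrt{k!\,\kappa^k}}.
\]
\end{lemma}

\begin{proof}
Let $\tilde Q(x)=\EE Q(x+\ii\zeta)$, and choose $P$ with $\tilde Q(x)=\EE P(x+g/\sqrt\kappa)$. Integrating by parts in $\zeta$ and then in $g$, we get
\[
\EE[\eta Q(\eta)]=\EE[h\tilde Q(h)-\tilde Q'(h)]=\EE[(h-\sqrt\kappa\,g)P(h+g/\sqrt\kappa)]=\EE[\chi P(h+g/\sqrt\kappa)].
\]
Apply \eqref{eq:smooth} to $\tilde Q$, and use $\tilde Q^{(k)}(h)=\EE[Q^{(k)}(\eta)\mid h]$.
\end{proof}

\subsection{Setup and Lemmas}

\subsubsection*{Constants}
Fix $q\in(0,1)$ with $F(q)<q$. Since $\Phi$ is continuous (Lemma~\ref{lem:immse}), there is $s>\alpha J(q)$ such that $\gamma:=\Phi(s)<q$. Let $\kappa:=q/(1-q)$. Choose $\varepsilon\in(0,1/2)$ so small that
\begin{equation}
\label{eq:slack}
\frac{\gamma}{1-\gamma}<(1-\varepsilon)(\kappa-\varepsilon),\qquad \alpha J(q)<(1-\varepsilon)(s-\varepsilon),
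\end{equation}
and set
\[
\delta:=\frac{\varepsilon\sigma^2}{8},\qquad C_0:=\frac{4e}{\delta},\qquad \tau:=\frac{\varepsilon\delta}{8C_0}.
\]
Two large constants $b\in\NN$ and $M>0$ will be supplied by Lemma~\ref{lem:good}.

\subsubsection*{Side information}
Split $[n]$ into consecutive \emph{blocks} of size $b$, with at most one shorter block. Let $\cG$ be the $\sigma$-field generated by the multiset of entries of $\theta$ in each block, the labels $y$, and the variables $h_a\mathbf 1\{|h_a|>M\}$. The number $m$ in \eqref{eq:def-u} is a function of the multisets, and the law of $(h,y)$ given $\theta$ depends only on $m$. Hence, \emph{given $\cG$, the blocks $\theta_B$ and the variables $h_a$ are all independent and bounded}, and each $\theta_B$ is a uniformly random ordering of its multiset.

Let $S_0$ consist of the short block and all blocks with $\|\theta_B\|^2>b$. Let $R_0:=\{a:|h_a|>M\}$. Both sets are $\cG$-measurable. For each full block, define
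\[
W_B:=\Big(I_b+\frac{\theta_B\theta_B^\top}{\sigma^2b}\Big)^{-1}.
\]
Apply Lemmas~\ref{lem:stein-col} and~\ref{lem:stein-row} to the conditional laws of $\theta_B$ and $h_a$ given $\cG$, with the above $s,\gamma,\kappa$. Call the resulting objects $\psi_B,c_{B,k}$ and $\chi_a,r_{a,k}$. By Parseval's identity,
\begin{align}
\lambda_B&:=\EE[\psi_B^\top W_B^{-1}\psi_B\mid\cG]=\sum_k\EE\big[\|W_B^{-1/2}c_{B,k}(\theta_B)\|^2\mid\cG\big],\label{eq:lambda}\\
\mu_a&:=\EE[\chi_a^2\mid\cG]=\sum_k\EE[r_{a,k}(h_a)^2\mid\cG].\label{eq:mu}
\end{align}
State evolution enters the proof only through the next lemma, which is proved in Appendix~\ref{app:good}.

\begin{lemma}
\label{lem:good}
There are constants $b$ and $M$ and an event $\cE\in\cG$ of probability $1-o(1)$ on which $n/2\le m\le2n$ and
\begin{gather}
\sum_{B\in S_0}\|\theta_B\|^2\le\tau n,\qquad \sum_{a\in R_0}(h_a^2+1)\le\tau n,\label{eq:good1}\\
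\frac{1}{(1-\varepsilon)m}\sum_{B\notin S_0}\lambda_B\le\kappa-\varepsilon,\qquad
\frac{1}{(1-\varepsilon)m}\sum_{a\notin R_0}\mu_a\le s-\varepsilon.\label{eq:good2}
\end{gather}
\end{lemma}

From now on we condition on $\cG$ and assume that $\cE$ occurs. Let $C_1:=\max\{b(1+\sigma^{-2}),\,C_0(M^2+1)\}$. We take $D=\lfloor cn\rfloor$, where $c>0$ is so small that for all large $n$,
\begin{equation}
\label{eq:D}
(b+M^2+1)(2D+2)\le\tau n,\qquad \frac{16C_1\sqrt{(N+n)(D+1)}}{n}\le\frac\varepsilon2 .
\end{equation}

\subsubsection*{Seminorms}
For fixed $(\theta,h)$ and a polynomial $f$, write $\overline f$ for the mean of $f(X)$ under \eqref{eq:ngca}. For a positive semidefinite operator $\Gamma$ on $\RR^{N\times n}$, define
\[
\|f\|_\Gamma^2:=\sum_{k\ge0}\frac1{k!}\Big\langle\overline{\nabla^kf},\ \Gamma^{\otimes k}\,\overline{\nabla^kf}\Big\rangle .
\]
For tensor-valued $f$ we sum over the components. The means are always taken under \eqref{eq:ngca}, whatever $\Gamma$ is. The seminorm is a function of $(\theta,h)$, and it is nondecreasing in $\Gamma$. By the Hermite expansion of $f$,
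\begin{equation}
\label{eq:parseval}
\|f\|_{I_N\otimes\Sigma}^2=\overline{\|f\|^2}.
\end{equation}
Since $\overline{\nabla^kf}$ is a symmetric tensor, the multinomial theorem gives, for positive semidefinite $\Gamma,\Gamma_1,\dots,\Gamma_\ell$,
\begin{equation}
\label{eq:split}
\|f\|^2_{\Gamma+\Gamma_1+\dots+\Gamma_\ell}=\sum_{k\in\NN^\ell}\frac1{k!}\Big\|\bigotimes_{j=1}^\ell(\Gamma_j^{1/2}\nabla)^{\otimes k_j}f\Big\|_\Gamma^2 .
\end{equation}
One can think of $\Gamma$ as a budget of noise. By \eqref{eq:split}, spending part of the budget pays for derivatives of all orders in the corresponding directions.

\subsubsection*{States}
A \emph{state} is a triple $(S,R,p)$, where $S\supseteq S_0$ is a set of blocks, $R\supseteq R_0$ is a set of rows, and $p\in\NN^N$ is supported on $R$. Its \emph{size} is $|S\setminus S_0|+|R\setminus R_0|+|p|$, and we require the size to be at most $2D+2$. We write $\EE_{S,R}$ for the expectation given $\cG$, $\theta_S$ and $h_R$. The variables $\zeta$ and $G$ are never conditioned on. By \eqref{eq:good1} and \eqref{eq:D}, every state satisfies
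\begin{equation}
\label{eq:mass}
\|\theta_S\|^2\le2\tau n,\qquad \sum_{a\in R}(h_a^2+p_a+1)\le2\tau n .
\end{equation}

Let $I_S$ be the coordinate projection onto the blocks in $S$. Let $W_{S^c}$ be the block-diagonal matrix equal to $W_B$ for $B\notin S$ and to zero on $S$. Define
\[
V_S:=(1-\varepsilon)W_{S^c}+\delta I_S\in\RR^{n\times n},\qquad
U_R:=(1-\varepsilon)I_{R^c}+\delta I_R\in\RR^{N\times N}.
\]
Let $\Gamma(S,R)$ be the operator that acts on row $a$ of an $N\times n$ matrix by
\[
\Sigma-(1-\varepsilon)I_S\quad\text{if }a\notin R,\qquad\qquad \delta I_{S^c}+\delta I_n\quad\text{if }a\in R.
\]
The next lemma shows that revealing a column frees the budget $U_R$, and revealing a row frees the budget $V_S$.

\begin{lemma}
\label{lem:budget}
Every state satisfies $\Gamma(S,R)\succeq0$ and $V_S\preceq\Sigma$. For $S'\supseteq S$ and $R'\supseteq R$,
\begin{align}
\Gamma(S,R)&=\Gamma(S',R)+U_R\otimes I_{S'\setminus S},\label{eq:budget-col}\\
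\Gamma(S,R)&\succeq\Gamma(S,R')+I_{R'\setminus R}\otimes V_S.\label{eq:budget-row}
\end{align}
\end{lemma}

\begin{proof}
Equation \eqref{eq:budget-col} is immediate from the definitions. The other claims follow from
\begin{equation}
\label{eq:psd}
\Sigma-(1-\varepsilon)I_S\succeq(1-\varepsilon)W_{S^c}+2\delta I_n=V_S+\delta I_{S^c}+\delta I_n,
\end{equation}
which we now prove. We have $\Sigma^{-1}=I_n+\theta\theta^\top/(\sigma^2n)$. There are at most $n/b$ blocks outside $S$, so for $v\in\RR^n$,
\[
\frac{\langle\theta,v\rangle^2}{\sigma^2n}\le\Big(1+\frac\varepsilon2\Big)\sum_{B\notin S}\frac{\langle\theta_B,v_B\rangle^2}{\sigma^2b}+\Big(1+\frac2\varepsilon\Big)\frac{\|\theta_S\|^2}{\sigma^2n}\|v_S\|^2 .
\]
The last term is at most $\frac\varepsilon2\|v_S\|^2$ by \eqref{eq:mass} and the choice of $\tau$. Thus $\Sigma^{-1}\preceq(1+\frac\varepsilon2)(I_S+W_{S^c})^{-1}$, and inverting gives
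$(1-\varepsilon)(I_S+W_{S^c})\preceq(1-\frac\varepsilon2)\Sigma$.
Finally, $\Sigma\succeq(\sigma^2n/m)I_n\succeq(\sigma^2/2)I_n$, so $\frac\varepsilon2\Sigma\succeq2\delta I_n$. Adding the two bounds gives \eqref{eq:psd}.
\end{proof}

\subsection{The Main Estimate}

For a state $(S,R,p)$, define the weight
\[
w(p):=\prod_{a\in R}\prod_{i=1}^{p_a}C_0(h_a^2+i).
\]

\begin{proposition}
\label{prop:main}
Let $K,d\in\NN$, and let $(S,R,p)$ be a state of size at most $2D+2-2(K+d)$. For every polynomial map $f:\RR^{N\times n}\to(\RR^n)^{\otimes K}$ of degree at most $d$,
\begin{equation}
\label{eq:A}
m^{-K}\Big|\EE_{S,R}\big[\eta^p\langle\theta^{\otimes K},f(Z)\rangle\big]\Big|^2\le w(p)\,\kappa^K\,\EE_{S,R}\|V_S^{1/2}f\|^2_{\Gamma(S,R)}.\tag{A}
\end{equation}
For every polynomial map $f:\RR^{N\times n}\to(\RR^N)^{\otimes K}$ of degree at most $d$,
\begin{equation}
\label{eq:B}
m^{-K}\Big|\EE_{S,R}\big[\eta^p\langle\eta^{\otimes K},f(Z)\rangle\big]\Big|^2\le w(p)\,s^K\,\EE_{S,R}\|U_R^{1/2}f\|^2_{\Gamma(S,R)}.\tag{B}
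\end{equation}
\end{proposition}

\noindent The inequalities hold for each value of $(\theta_S,h_R)$, so $f$ may depend on these variables.

\begin{proof}
We first treat $K=0$ for all $d$, and then treat $K\ge1$ by induction on $d$.

\subsubsection*{The case $K=0$}
Here \eqref{eq:A} and \eqref{eq:B} coincide. Fix $(\theta,h)$, and let $t_a=\sum_ju_j\,\partial/\partial X_{aj}$. Then $\partial_\eta^k[f(Z)]=(t^kf)(Z)$ for $k\in\NN^N$. For real $x,x'$ we have
\[
\EE_\zeta\,e^{(x+x')\eta_a}=e^{xh_a-x^2/2}\,e^{-xx'}\,\EE_\zeta\,e^{x'\eta_a}.
\]
Comparing coefficients and using Lemma~\ref{lem:complex}, we obtain
\[
\EE[\eta^pf(Z)\mid\theta,h]=\sum_{k\le p}(-1)^{|k|}\binom pk\He_{p-k}(h)\,\overline{t^kf}.
\]
Since $\|u\|\le1$, we have $\Gamma(S,R)\succeq\delta I_R\otimes uu^\top$. Hence \eqref{eq:split} gives $\sum_{k\le p}\delta^{|k|}(\overline{t^kf})^2/k!\le\|f\|^2_{\Gamma(S,R)}$. By the Cauchy--Schwarz inequality,
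\[
\big|\EE[\eta^pf(Z)\mid\theta,h]\big|^2\le\|f\|^2_{\Gamma(S,R)}\prod_{a\in R}\sum_{k=0}^{p_a}\binom{p_a}{k}^2\He_{p_a-k}(h_a)^2\,\frac{k!}{\delta^k}.
\]
We have $\He_\ell(x)^2\le\EE(x^2+\zeta_1^2)^\ell\le(x^2+2\ell)^\ell$, together with $k!\le p_a^k$ and $\delta\le1/2$. So the factor for row $a$ is at most
\[
\Big(\frac{4(h_a^2+p_a)}{\delta}\Big)^{p_a}\le\prod_{i=1}^{p_a}C_0(h_a^2+i),
\]
where we used $h_a^2+i\ge(i/p_a)(h_a^2+p_a)$ and $p_a!\ge(p_a/e)^{p_a}$. Averaging over $(\theta,h)$ with Jensen's inequality proves the case $K=0$.

\subsubsection*{Setting up the induction}
Let $K\ge1$, and assume both inequalities for all degrees smaller than $d$. Below we apply them to derivatives of $f$ of order $K'\le d$, which have degree at most $d'=d-K'$, in a state whose size has grown by at most $2K$. The size condition then still holds. The required inequality is available from the induction hypothesis if $K'\ge1$, and from the case above if $K'=0$.

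Given a $K$-tuple of blocks, we call a position \emph{old} if its block is in $S$, \emph{single} if its block is outside $S$ and occurs once in the tuple, and \emph{repeated} otherwise. We use the same terms for tuples of rows, with $R$ in place of $S$. We will integrate by parts at the single positions only.

\subsubsection*{Proof of \eqref{eq:A}}
Write
\[
\langle\theta^{\otimes K},f\rangle=\sum_{\bB}\langle\theta_{B_1}\otimes\dots\otimes\theta_{B_K},f_\bB\rangle,
\]
where $\bB=(B_1,\dots,B_K)$ ranges over tuples of blocks and $f_\bB$ is the corresponding part of $f$. Fix $\bB$ and let $S'=S\cup\{B_1,\dots,B_K\}$. Let $k=(k_\ell)$ assign a multi-index $k_\ell\in\NN^{B_\ell}$ to each single position $\ell$. Let $C_{\bB,k}$ be the tensor product whose $\ell$th factor is $c_{B_\ell,k_\ell}(\theta_{B_\ell})$ if $\ell$ is single, and $\theta_{B_\ell}$ otherwise. It is a function of $\theta_{S'}$.

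The number $m$ is fixed by $\cG$, so $Z$ is an affine function of $\theta$. For a polynomial $P$ we thus have
\[
\partial_\theta^k[P(Z)]=m^{-|k|/2}\langle\eta^{\otimes|k|},(\nabla^k_{\rm col}P)(Z)\rangle,
\]
where $\nabla^k_{\rm col}$ takes the gradient in each column as many times as $k$ prescribes. The blocks are independent, so we may apply Lemma~\ref{lem:stein-col} to each single block in turn. This gives
\[
\EE_{S,R}\big[\eta^p\langle\theta^{\otimes K},f(Z)\rangle\big]=\sum_{\bB,k}\frac{m^{-|k|/2}}{\sqrt{k!\,s^{|k|}}}\,\EE_{S,R}\Big[\eta^p\big\langle\eta^{\otimes|k|},\nabla^k_{\rm col}\langle C_{\bB,k},f_\bB\rangle(Z)\big\rangle\Big].
\]
In each term, condition further on $\theta_{S'}$ and apply \eqref{eq:B} in the state $(S',R,p)$. The powers of $s$ cancel. The matrix $V_S$ is block diagonal, and its blocks along $\bB$ are functions of $\theta_{S'}$. Writing $\langle C_{\bB,k},f_\bB\rangle=\langle V_S^{-1/2}C_{\bB,k},V_S^{1/2}f_\bB\rangle$, we see that the term $(\bB,k)$ has absolute value at most
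\[
\sqrt{w(p)}\;\EE_{S,R}\Big[\|V_S^{-1/2}C_{\bB,k}\|\,\big(\EE_{S',R}\,Y_{\bB,k}\big)^{1/2}\Big],\qquad
Y_{\bB,k}:=\frac1{k!}\big\|(U_R^{1/2}\nabla_{\rm col})^k\,V_S^{1/2}f_\bB\big\|^2_{\Gamma(S',R)} .
\]
By \eqref{eq:split} and \eqref{eq:budget-col}, we have $\sum_kY_{\bB,k}\le\|V_S^{1/2}f_\bB\|^2_{\Gamma(S,R)}$. Apply the Cauchy--Schwarz inequality jointly to the sums and the expectation. The left-hand side of \eqref{eq:A} is then at most
\[
w(p)\,\Xi\;\EE_{S,R}\|V_S^{1/2}f\|^2_{\Gamma(S,R)},\qquad\text{where}\quad
\Xi:=m^{-K}\sum_{\bB,k}\EE_{S,R}\|V_S^{-1/2}C_{\bB,k}\|^2 .
\]

It remains to show that $\Xi\le\kappa^K$. Fix which positions are single, old and repeated. The corresponding part of $\Xi$ is at most a product of three sums.
\begin{itemize}
\item By \eqref{eq:lambda} and \eqref{eq:good2}, each single position contributes at most $\kappa-\varepsilon$.
\item By \eqref{eq:mass}, each old position contributes $\|\theta_S\|^2/(\delta m)\le4\tau/\delta\le\varepsilon/2$.
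\item For $B\notin S$ we have $\|V_S^{-1/2}\theta_B\|^2/m\le4C_1/n$. By Lemma~\ref{lem:count} and \eqref{eq:D}, any $j\le K\le D+1$ repeated positions together contribute at most
\begin{equation}
\label{eq:rep}
\Big(\frac{4C_1}{n}\Big)^j\big(4\sqrt{(N+n)j}\big)^j\le\Big(\frac\varepsilon2\Big)^j .
\end{equation}
\end{itemize}
Summing over the types of the positions gives $\Xi\le(\kappa-\varepsilon+\frac\varepsilon2+\frac\varepsilon2)^K=\kappa^K$.

\subsubsection*{Proof of \eqref{eq:B}}
Write $\langle\eta^{\otimes K},f\rangle=\sum_\ba\eta_{a_1}\cdots\eta_{a_K}f_\ba$, where $\ba\in[N]^K$. Fix $\ba$, and let
\[
R'=R\cup\{a_1,\dots,a_K\},\qquad p'=p+\sum_{\ell\text{ not single}}e_{a_\ell},\qquad U_\ba=\prod_{\ell=1}^K(U_R)_{a_\ell a_\ell}.
\]
Let $k=(k_\ell)$ assign an integer $k_\ell\ge0$ to each single position, and let $r_{\ba,k}=\prod_{\ell\text{ single}}r_{a_\ell,k_\ell}(h_{a_\ell})$. The monomial $\eta^{p'}$ does not involve the single rows. Applying Lemma~\ref{lem:stein-row} to each of these rows, we get
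\[
\EE_{S,R}\big[\eta^p\langle\eta^{\otimes K},f(Z)\rangle\big]=\sum_{\ba,k}\frac{m^{-|k|/2}}{\sqrt{k!\,\kappa^{|k|}}}\,\EE_{S,R}\Big[r_{\ba,k}\,\eta^{p'}\big\langle\theta^{\otimes|k|},(\nabla^k_{\rm row}f_\ba)(Z)\big\rangle\Big],
\]
where $\nabla^k_{\rm row}$ takes the gradient in row $a_\ell$ exactly $k_\ell$ times. Condition further on $h_{R'}$ and apply \eqref{eq:A} in the state $(S,R',p')$. The term $(\ba,k)$ has absolute value at most
\[
\EE_{S,R}\Big[|r_{\ba,k}|\sqrt{w(p')}\,\big(\EE_{S,R'}\,Y_{\ba,k}\big)^{1/2}\Big],\qquad
Y_{\ba,k}:=\frac1{k!}\big\|(V_S^{1/2}\nabla_{\rm row})^kf_\ba\big\|^2_{\Gamma(S,R')}.
\]
By \eqref{eq:split} and \eqref{eq:budget-row}, we have $\sum_kY_{\ba,k}\le\|f_\ba\|^2_{\Gamma(S,R)}$. By the Cauchy--Schwarz inequality with weights $U_\ba$, the left-hand side of \eqref{eq:B} is at most
\[
w(p)\,\Xi'\;\EE_{S,R}\|U_R^{1/2}f\|^2_{\Gamma(S,R)},\qquad\text{where}\quad
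\Xi':=m^{-K}\sum_{\ba,k}\frac{1}{U_\ba}\,\EE_{S,R}\Big[r_{\ba,k}^2\,\frac{w(p')}{w(p)}\Big].
\]

We bound $\Xi'$ in the same way as $\Xi$.
\begin{itemize}
\item By \eqref{eq:mu} and \eqref{eq:good2}, each single position contributes at most $s-\varepsilon$.
\item Add the old positions to $p$ one at a time. If the current multi-index is $\tilde p$, then adding $e_a$ multiplies the weight by $C_0(h_a^2+\tilde p_a+1)$. By \eqref{eq:mass} for the state $(S,R,\tilde p)$, each old position contributes at most $2C_0\tau n/(\delta m)\le\varepsilon/2$.
\item A row $a\notin R$ has $|h_a|\le M$. If it occurs $i\ge2$ times, it multiplies the weight by at most $i!\,C_1^i$, so its total factor is at most $i!\,(4C_1/n)^i$. By Lemma~\ref{lem:count}, the repeated positions again obey \eqref{eq:rep}.
\end{itemize}
Hence $\Xi'\le s^K$, which completes the induction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

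Let $f\in\mathcal F_D$. Given $\cG$, it is a fixed polynomial map of $X$. On $\cE$, apply \eqref{eq:A} with $K=1$, $d=D$ and the state $(S_0,R_0,0)$. Write $\EE_0=\EE_{S_0,R_0}$. Lemma~\ref{lem:complex} lets us replace $Z$ by $X$ on the left-hand side. On the right-hand side, \eqref{eq:psd} gives $\Gamma(S_0,R_0)\preceq I_N\otimes\Sigma$ and $V_{S_0}\preceq\Sigma$. Together with \eqref{eq:parseval} and Jensen's inequality, this yields
\[
\big(\EE_0\langle u,f\rangle\big)^2\le\kappa\,\EE_0[f^\top\Sigma f]\le\kappa\Big(\EE_0\|f\|^2-\big(\EE_0\langle u,f\rangle\big)^2\Big).
\]
Since $\kappa/(1+\kappa)=q$, we obtain $(\EE_0\langle\theta,f\rangle)^2\le qm\,\EE_0\|f\|^2$. Therefore, on $\cE$,
\[
\EE_0\|f-\theta\|^2\ge\|\theta\|^2-2\sqrt{qm\,\EE_0\|f\|^2}+\EE_0\|f\|^2\ge\|\theta\|^2-qm .
\]
The loss is nonnegative outside $\cE$, so $\MMSE_{\le D}\ge\EE[\mathbf 1_\cE(\|\theta\|^2-qm)/n]$. The variable inside this expectation is bounded and converges in probability to $\rho-q$. This proves the first claim. The second follows by letting $q$ decrease to $q_*$ through points with $F(q)<q$. \qed

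\appendix

\section{Additional Proofs}

\subsection{Proof of Lemma~\ref{lem:good}}
\label{app:good}

We first show that knowing the multiset of a long block hardly helps to denoise it. This phenomenon is familiar in compound decision theory \cite{GR09}; we include a proof of the form we need.

\begin{lemma}
\label{lem:multiset}
Let $\vartheta\sim\pi^{\otimes b}$, let $\cM$ be the multiset of its entries, and let $O_t=\sqrt t\,\vartheta+g$ with $g\sim\cN(0,I_b)$. For every $s>0$,
\[
\frac1b\,\EE\big\|\EE[\vartheta\mid O_s,\cM]-\EE[\vartheta\mid O_s]\big\|^2\to0\qquad\text{as }b\to\infty .
\]
\end{lemma}

\begin{proof}
Let $\mmse_b(t)=\frac1b\EE\|\vartheta-\EE[\vartheta\mid O_t,\cM]\|^2$. This function is nonincreasing and is at most $\mmse(t)$. The quantity in the lemma equals $\mmse(s)-\mmse_b(s)$. By the chain rule and Lemma~\ref{lem:immse},
\begin{equation}
\label{eq:info}
I(\cM;O_t)=I(\vartheta;O_t)-I(\vartheta;O_t\mid\cM)=\frac b2\int_0^t\big(\mmse(x)-\mmse_b(x)\big)\,dx .
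\end{equation}
Fix $\beta>0$. Quantize each entry to one of $L$ values, with mean squared error at most $\beta$, and let $\cM'$ be the quantized multiset. Its entropy is at most $L\log(b+1)$. Compare the law of $O_t$ given $\cM$ with the law obtained by feeding a uniform ordering of $\cM'$ into the same channel. Using the same ordering for both and the convexity of relative entropy, we get $I(\cM;O_t\mid\cM')\le tb\beta/2$. Thus $I(\cM;O_t)\le L\log(b+1)+tb\beta/2$, and since $\beta$ is arbitrary, $I(\cM;O_t)=o(b)$.

For $t>s$, the integral in \eqref{eq:info} is at least $(t-s)(\mmse(t)-\mmse_b(s))$. Hence $\liminf_b\mmse_b(s)\ge\mmse(t)$. Let $t$ decrease to $s$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:good}]
The law of large numbers gives $m/n\to1$ in probability.

Consider one full block. Let $\hat\theta_B$ be the conditional mean in the definition of $\psi_B$, so that $\psi_B=(\hat\theta_B-\gamma\theta_B)/(1-\gamma)$. By Lemma~\ref{lem:multiset} and the law of large numbers, as $b\to\infty$,
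\[
\frac{\|\hat\theta_B\|^2}{b}\to\gamma,\qquad \frac{\langle\hat\theta_B,\theta_B\rangle}{b}\to\gamma,\qquad \frac{\|\theta_B\|^2}{b}\to\rho
\]
in probability. Since $\sigma^2=1-\rho$, it follows that
\[
\frac{\psi_B^\top W_B^{-1}\psi_B}{b}=\frac{\|\psi_B\|^2}{b}+\frac{\langle\psi_B,\theta_B\rangle^2}{\sigma^2b^2}
\to\frac{\gamma-2\gamma^2+\gamma^2\rho+\gamma^2(1-\rho)}{(1-\gamma)^2}=\frac{\gamma}{1-\gamma}.
\]
The vector $\hat\theta_B$ is an average of reorderings of $\theta_B$, so $\|\hat\theta_B\|\le\|\theta_B\|$. The left-hand side is therefore bounded when $B\notin S_0$, and
\[
\frac1b\,\EE[\lambda_B\mathbf 1\{B\notin S_0\}]\to\frac{\gamma}{1-\gamma}.
\]
Also $\frac1b\EE[\|\theta_B\|^2\mathbf 1\{B\in S_0\}]\to0$, because $\|\theta_B\|^2/b\to\rho<1$ in $L^1$. Fix $b$ large. The full blocks are i.i.d., and the short block contributes $o(n)$ in probability. The law of large numbers and \eqref{eq:slack} now give the first inequalities in \eqref{eq:good1} and \eqref{eq:good2}.

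The variables $h_a$ are i.i.d.\ $\cN(0,1)$, so the second inequality in \eqref{eq:good1} holds with probability $1-o(1)$ for large $M$. For the last inequality, condition on the multisets and put $v=\sqrt{m/n}$. The variables $\mu_a$ are then i.i.d., with second moment at most $3(1+\kappa)^2$. Their mean is $v^{-2}\EE[\EE[T\mid O]^2]$, where
\[
T=z-\sqrt\kappa\,g',\qquad O=\big(y,\ z+g'/\sqrt\kappa,\ z\mathbf 1\{|z|>vM\}\big),
\]
the variables $z,g'$ are independent $\cN(0,v^2)$, and $y\sim\mathsf K(\cdot\mid z)$. As $v\to1$ and $M\to\infty$, the law of $(T,O)$ converges in total variation to its version with $v=1$ and with the last coordinate of $O$ equal to zero. In that version, $\omega:=q(z+g'/\sqrt\kappa)$ has variance $q$ and covariance $q$ with $z$, and $T=(z-\omega)/(1-q)$. By Lemma~\ref{lem:tv}, the mean of $\mu_a$ thus tends to $J(q)$. For large fixed $M$, Chebyshev's inequality and \eqref{eq:slack} give the second inequality in \eqref{eq:good2}.
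\end{proof}

\subsection{Proof of Proposition~\ref{prop:generic}}

Let $T=\rho+\sigma^2$. Let $\beta$ be a standard Brownian motion, put $z=\beta_T$, and draw $y\sim\mathsf K(\cdot\mid z)$. By the Markov property, $J(q)=\EE Y_q^2$, where
\[
Y_q=\EE\Big[\frac{z-\beta_q}{T-q}\;\Big|\;y,(\beta_t)_{t\le q}\Big].
\]
For $q<q'$, the conditional mean of $(z-\beta_{q'})/(T-q')$ given $z$, $y$ and $(\beta_t)_{t\le q}$ is $(z-\beta_q)/(T-q)$. Hence $Y$ is a martingale, and $J$ and $F$ are nondecreasing. It follows that $q_t$ is nondecreasing, and that $q_t\le q$ for all $t$ whenever $F(q)<q$. Thus $q_\amp$ exists and $q_\amp\le q_*$.

By Lemma~\ref{lem:tv}, $J$ is jointly continuous in $(q,\sigma)$ on the set $\{\sigma\ge0,\ 0<q<\rho+\sigma^2\}$. Suppose that $J(0)>0$, and let $\alpha'>\alpha$. Then $q':=q_\amp(\alpha')$ is positive and satisfies $q'=\Phi(\alpha'J(q'))$. Since $\Phi$ is strictly increasing, $\Phi(\alpha J(q'))<q'$. Therefore
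\[
q_\amp(\alpha)\le q_*(\alpha)\le q_\amp(\alpha').
\]
So $q_\amp=q_*$ at every continuity point of the nondecreasing function $\alpha\mapsto q_\amp(\alpha)$. \qed

\subsection{Proofs of Corollaries~\ref{cor:lin} and~\ref{cor:small}}

\begin{proof}[Proof of Corollary~\ref{cor:lin}]
Substitute $t=\rho-q$ in Theorem~\ref{thm:main} and Proposition~\ref{prop:generic} to get the first two claims. If $\alpha<\alpha_\amp$, pick $s$ with $s\cdot\mmse(s)>\alpha$ and let $t=\alpha/s$. Then $\mmse(\alpha/(\sigma^2+t))\ge\mmse(s)>t$ for every $\sigma$.

For the last claim, minimize $\|y-X\theta'/\sqrt n\|^2$ over the $L^n$ vectors $\theta'$ with entries in the support of $\pi$. With probability $1-o(1)$, the value at $\theta$ is at most $2\sigma^2N$. Let $t=6\sigma^2L^{2/\alpha}$. If $\|\theta'-\theta\|^2\ge tn$, then the value at $\theta'$ is at least $t$ times a $\chi^2_N$ variable. Since $\PP\{\chi^2_N\le xN\}\le(ex)^{N/2}$, the probability that some such $\theta'$ has value at most $2\sigma^2N$ is at most $L^n(e/3)^{N/2}L^{-N/\alpha}=o(1)$. The loss per coordinate is bounded, so the claim follows.
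\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
By the joint continuity of $J$ noted above, $F(q)\to F_0(q)<q$ as $\sigma\to0$. Apply Theorem~\ref{thm:main}.
\end{proof}

\section{Probability and Counting Tools}

\begin{lemma}[Gaussian channel \cite{GSV05,GWSV11}]
\label{lem:immse}
Let $\vartheta\in\RR^b$ have a finite second moment, and let $O_t=\sqrt t\,\vartheta+g$ for an independent $g\sim\cN(0,I_b)$. Then
\[
I(\vartheta;O_t)=\frac12\int_0^t\EE\|\vartheta-\EE[\vartheta\mid O_x]\|^2\,dx .
\]
If $b=1$ and $\vartheta$ is not constant, the integrand is continuous and strictly decreasing on $[0,\infty)$.
\end{lemma}

\begin{lemma}
\label{lem:tv}
Suppose that the laws of $(T_i,O_i)$ converge in total variation to the law of $(T,O)$, where $T_i$ is real and $\sup_i\EE T_i^4<\infty$. Then $\EE[\EE[T_i\mid O_i]^2]\to\EE[\EE[T\mid O]^2]$.
\end{lemma}

\begin{proof}
Clipping $T_i$ and $T$ to $[-A,A]$ changes their conditional means by $O(1/A)$ in $L^2$, uniformly in $i$. If $|T|\le A$, then $\EE[\EE[T\mid O]^2]=\sup_{|\phi|\le A}\EE[2T\phi(O)-\phi(O)^2]$, which is Lipschitz in total variation.
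\end{proof}

\begin{lemma}
\label{lem:count}
Let $1\le j\le L$, and let $I$ be a set with at most $L$ elements. For a tuple in $I^j$, let $k_i$ be the multiplicity of $i\in I$. The sum of $\prod_ik_i!$ over all tuples in which no $k_i$ equals $1$ is at most $(4\sqrt{Lj})^j$.
\end{lemma}

\begin{proof}
The sum is $j!$ times the number of $k\in(\NN\setminus\{1\})^I$ with $|k|=j$. For $x\in(0,1/2]$, that number is at most
\[
x^{-j}\Big(1+\frac{x^2}{1-x}\Big)^L\le x^{-j}e^{2x^2L}.
\]
Take $x=\frac12\sqrt{j/L}$, and use $j!\le j^j$ and $2\sqrt e\le4$.
\end{proof}

\begin{thebibliography}{GWSV11}

\bibitem[AV23]{AV23} G.~Arpino and R.~Venkataramanan. Statistical-computational tradeoffs in mixed sparse linear regression. \emph{COLT}, 2023.

\bibitem[BEH+22]{BEH22} A.~S. Bandeira, A.~El Alaoui, S.~B. Hopkins, T.~Schramm, A.~S. Wein, and I.~Zadik. The Franz--Parisi criterion and computational trade-offs in high dimensional statistics. \emph{NeurIPS}, 2022.

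\bibitem[BKM+19]{BKM19} J.~Barbier, F.~Krzakala, N.~Macris, L.~Miolane, and L.~Zdeborov\'a. Optimal errors and phase transitions in high-dimensional generalized linear models. \emph{Proc. Natl. Acad. Sci. USA}, 2019.

\bibitem[BM11]{BM11} M.~Bayati and A.~Montanari. The dynamics of message passing on dense graphs, with applications to compressed sensing. \emph{IEEE Trans. Inform. Theory}, 2011.

\bibitem[BDT24]{BDT24} R.-D. Buhai, J.~Ding, and S.~Tiegel. Computational-statistical gaps for improper learning in sparse linear regression. arXiv:2402.14103, 2024.

\bibitem[BHJK25]{BHJK25} R.-D. Buhai, J.-T. Hsieh, A.~Jain, and P.~K. Kothari. The quasi-polynomial low-degree conjecture is false. \emph{FOCS}, 2025.

\bibitem[CM22]{CM22} M.~Celentano and A.~Montanari. Fundamental barriers to high-dimensional regression with convex penalties. \emph{Ann. Statist.}, 2022.

\bibitem[CMW20]{CMW20} M.~Celentano, A.~Montanari, and Y.~Wu. The estimation error of general first order methods. \emph{COLT}, 2020.

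\bibitem[DPLB24]{DPLB24} A.~Damian, L.~Pillaud-Vivien, J.~D. Lee, and J.~Bruna. Computational-statistical gaps in Gaussian single-index models. \emph{COLT}, 2024.

\bibitem[DKS17]{DKS17} I.~Diakonikolas, D.~M. Kane, and A.~Stewart. Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. \emph{FOCS}, 2017.

\bibitem[DMM09]{DMM09} D.~L. Donoho, A.~Maleki, and A.~Montanari. Message-passing algorithms for compressed sensing. \emph{Proc. Natl. Acad. Sci. USA}, 2009.

\bibitem[FS26]{FS26} D.~Fu and Y.~Sohn. Low-degree estimation thresholds in planted hypergraphs and tensor PCA. arXiv:2605.30113, 2026.

\bibitem[GKZ21]{GKZ21} D.~Gamarnik, E.~C. K{\i}z{\i}lda\u{g}, and I.~Zadik. Inference in high-dimensional linear regression via lattice basis reduction and integer relation detection. \emph{IEEE Trans. Inform. Theory}, 2021.

\bibitem[GR09]{GR09} E.~Greenshtein and Y.~Ritov. Asymptotic efficiency of simple decisions for the compound decision problem. In \emph{Optimality: The Third Erich L. Lehmann Symposium}, 2009.

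\bibitem[GSV05]{GSV05} D.~Guo, S.~Shamai, and S.~Verd\'u. Mutual information and minimum mean-square error in Gaussian channels. \emph{IEEE Trans. Inform. Theory}, 2005.

\bibitem[GWSV11]{GWSV11} D.~Guo, Y.~Wu, S.~Shamai, and S.~Verd\'u. Estimation in Gaussian noise: Properties of the minimum mean-square error. \emph{IEEE Trans. Inform. Theory}, 2011.

\bibitem[HM25]{HM25} H.~Huang and E.~Mossel. Optimal low degree hardness for broadcasting on trees. Preprint, 2025.

\bibitem[JM13]{JM13} A.~Javanmard and A.~Montanari. State evolution for general approximate message passing algorithms, with applications to spatial coupling. \emph{Inf. Inference}, 2013.

\bibitem[JV26]{JV26} H.~Jia and A.~Vijayaraghavan. Low-degree method fails to predict robust subspace recovery. arXiv:2603.02594, 2026.

\bibitem[KKMR24]{KKMR24} J.~Kelner, F.~Koehler, R.~Meka, and D.~Rohatgi. Lasso with latents: Efficient estimation, covariate rescaling, and computational-statistical gaps. arXiv:2402.15409, 2024.

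\bibitem[KMS+12]{KMS12} F.~Krzakala, M.~M\'ezard, F.~Sausset, Y.~Sun, and L.~Zdeborov\'a. Statistical-physics-based reconstruction in compressed sensing. \emph{Phys. Rev. X}, 2012.

\bibitem[KWB22]{KWB22} D.~Kunisky, A.~S. Wein, and A.~S. Bandeira. Notes on computational hardness of hypothesis testing: Predictions using the low-degree likelihood ratio. In \emph{Mathematical Analysis, its Applications and Computation}, 2022.

\bibitem[MW21]{MW21} C.~Mao and A.~S. Wein. Optimal spectral recovery of a planted vector in a subspace. arXiv:2105.15081, 2021.

\bibitem[MoW25]{MoW25} A.~Montanari and A.~S. Wein. Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation. \emph{Probab. Theory Related Fields}, 191:181--233, 2025.

\bibitem[MWu24]{MWu24} A.~Montanari and Y.~Wu. Statistically optimal first order algorithms: A proof via orthogonalization. \emph{Inf. Inference}, 2024.

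\bibitem[Ran11]{Ran11} S.~Rangan. Generalized approximate message passing for estimation with random linear mixing. \emph{ISIT}, 2011.

\bibitem[RP19]{RP19} G.~Reeves and H.~D. Pfister. The replica-symmetric prediction for random linear estimation with Gaussian matrices is exact. \emph{IEEE Trans. Inform. Theory}, 2019.

\bibitem[SW22]{SW22} T.~Schramm and A.~S. Wein. Computational barriers to estimation from low-degree polynomials. \emph{Ann. Statist.}, 2022.

\bibitem[SoW25]{SoW25} Y.~Sohn and A.~S. Wein. Sharp phase transitions in estimation with low-degree polynomials. \emph{STOC}, 2025.

\bibitem[SZB21]{SZB21} M.~J. Song, I.~Zadik, and J.~Bruna. On the cryptographic hardness of learning single periodic neurons. \emph{NeurIPS}, 2021.

\bibitem[Wei25]{Wei25} A.~S. Wein. Computational complexity of statistics: New insights from low-degree polynomials. Preprint, 2025.

\end{thebibliography}

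\end{document}
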